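\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.6cm]{geometry}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\def\be{\begin{equation}}
\def\ee{\end{equation}}
\def\p{\partial}
\def\eN{\varepsilon_N}
\def\Re{\operatorname{Re}}

\begin{document}

\begin{center}
{\LARGE\bf Convergence and breaking of solutions of the\\[2mm] Whitham equations in the thermodynamic limit}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
Solutions of the genus-$N$ KdV--Whitham equations with initial data in the thermodynamic spectral scaling are proved to converge, as $N\to\infty$, to the solution of the kinetic equation for a dense soliton gas. The weak error is $O((1+T)\log N/N)$ for as long as the classical solution exists. The lifespans converge to an explicit time $T_*$, which is finite exactly when the band centres decrease somewhere in space. If the centres are constant, the lifespan is exponentially large, and under a nondegeneracy condition its exact order is $N^{-3/2}e^{\gamma_*N}$.
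\end{abstract}

\section{Introduction}

The Whitham equations \cite{FFM} govern slow modulations of $N$-gap solutions of the Korteweg--de Vries (KdV) equation
\[
u_t-6uu_x+u_{xxx}=0 .
\]
El \cite{El} considered them for spectra with gaps of order $1/N$ and exponentially narrow bands, a scaling due to Venakides \cite{V}. Letting $N\to\infty$ in the coefficients, he obtained the kinetic equation
\be\label{kin}
\p_Tf+\p_X(sf)=0,\qquad
s(\eta)=4\eta^2+\frac1\eta\int\log\left|\frac{\eta+\mu}{\eta-\mu}\right|f(\mu)\,[s(\eta)-s(\mu)]\,d\mu ,
\ee
which extends Zakharov's equation \cite{Z} to finite density. (Our $s$ has the opposite sign to that of \cite{El}.) The derivation is formal. It presupposes that the Whitham solutions exist on a time interval independent of $N$ and retain the scaling there. Neither point is evident. The Whitham system is genuinely nonlinear \cite{Lev}, so its solutions generally break, whereas the isospectral reductions of (\ref{kin}) are linearly degenerate \cite{EKPZ}.

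The closest rigorous work concerns a spectrum that does not depend on $X,T$. Kuijlaars and Tovbis \cite{KT} solved the limiting integral equations by potential theory. Tovbis and Wang \cite{TW}, working with the focusing NLS equation, proved convergence of the wavenumbers and averaged densities, with error $O(\log N/N)$ in the Lipschitz case. For the dynamics, \cite{CERT} identifies condensate solutions of (\ref{kin}) with Whitham solutions of fixed genus, and \cite{GGJMM} follows a trial soliton through a deterministic modified KdV gas. H\"ubner and Doyon \cite{HD} solve equations of the type (\ref{kin}) under a bound on the density. Hydrodynamic limits have been proved for the box-ball system \cite{CS} and, at small density, for the Toda lattice \cite{AN}, and soliton positions in a KdV gas are constructed in \cite{D}. We know of no result on the limit of \emph{solutions} of the Whitham equations in this scaling, or on their lifespan $T_N$.

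This paper settles both questions for smooth data with spectrum bounded away from zero. Both the density of bands and the band widths may depend on $X$, as in \cite{El}, and no smallness is assumed. In Section 6 we prove convergence to (\ref{kin}) on the whole interval $0\le T<T_N$ (Theorem \ref{T1}). In Section 7 we show that $T_N$ tends to an explicit $T_*\in(0,\infty]$, and that before $T_*$ the scaling persists and the convergence is pointwise (Theorem \ref{T2}). When $T_*$ is finite, the classical Whitham solutions thus cease to exist although the kinetic solution has no singularity. For constant band centres we find the exponentially large lifespan (Theorem \ref{T3}).

Several tools come from earlier work. The potential-theoretic setting is that of \cite{LL,KT}. The integrated form (\ref{hod}) of the kinetic equation is a version of those in \cite{DSY,HD}. Lemma \ref{L2}(b), apart from its estimate of $D_j$, is a KdV counterpart of results in \cite{TW}. The Riccati argument goes back to Lax \cite{Lax}. The new steps are a comparison principle between the finite-genus and kinetic solutions, and estimates of the gradients and of the genuine nonlinearity that are uniform in the genus.

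\section{The Whitham equations: definitions and exact relations}

Write the spectral parameter as $E=-z^2$. The spectrum consists of $E\ge0$ and of $N$ bands $z\in I_j=[a_j,b_j]$, where $0<a_1<b_1<\dots<b_N$. The edge $E=0$ is a Riemann invariant and is kept constant. The components of $(0,\infty)\setminus\bigcup I_j$ are called gaps. With $R^2=\prod_j(z^2-a_j^2)(z^2-b_j^2)$, the quasimomentum and quasienergy differentials are
\[
dp=\frac{\Pi(z^2)}{R}\,dz=(1+O(z^{-2}))\,dz,\qquad dq=\frac{\tilde\Pi(z^2)}{R}\,dz=(12z^2+O(z^{-2}))\,dz .
\]
The polynomials $\Pi,\tilde\Pi$ are fixed by requiring zero integrals over the $N$ bounded gaps. In particular, $\Pi$ has one zero in each of these gaps and no others. The Whitham equations have the equivalent forms \cite{FFM}
\be\label{Wh}
\p_T\,dp+\p_X\,dq=0,\qquad\qquad \p_Tr+\frac{dq}{dp}(r)\,\p_Xr=0\quad(r=a_j,b_j).
\ee

A \emph{classical solution} on $\mathbb R\times[0,T]$ is a smooth solution with bounded derivatives whose values lie in a compact subset of $\{0<a_1<\dots<b_N\}$. For data with these properties a classical solution exists locally and is unique. It can be continued as long as its values stay in such a compact set and its first derivatives stay bounded \cite{RY}. We denote the supremum of the admissible $T$ by $T_N$. Each edge is constant along its characteristic, so the bands remain in any interval $\Lambda=[\eta_-,\eta_+]\subset(0,\infty)$ that contains them initially.

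Let $G(z,\mu)=\log|(z+\mu)/(z-\mu)|$ be the Green function of the half-plane $\Re z>0$, and let $G\nu(z)=\int G(z,\mu)\nu(d\mu)$. We identify measures with their densities. We shall use the maximum principle in the following form: for $\nu\in L^p(\Lambda)$, $p>1$, and $\varepsilon\ge0$,
\be\label{MP}
G\nu\le\varepsilon\ \text{ a.e. on }\{\nu>0\}\quad\Longrightarrow\quad G\nu\le\varepsilon\ \text{ everywhere}.
\ee
Indeed, $G\nu$ is continuous, and it is subharmonic on the bounded open set $\{G\nu>\varepsilon\}$ if $\varepsilon>0$. The case $\varepsilon=0$ follows by a limit.

The functions $P^N=\Re\int_0^zdp$ and $Q^N=\Re\int_0^zdq$ vanish on the bands and on the imaginary axis. Hence
\be\label{PQN}
P^N=\Re z-GF,\qquad Q^N=4\Re z^3-GW ,
\ee
where the density of states $F$ and its flux $W$ are supported on the bands and satisfy $\p_TF+\p_XW=0$. Their masses $f_j,w_j$ on $I_j$ are the wavenumbers and frequencies divided by $2\pi$, and $\p_Tf_j+\p_Xw_j=0$. We put $U_j=w_j/f_j$.

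For the single band $[0,\eta_+]$ the corresponding densities are $F_*=\eta/(\pi\sqrt{\eta_+^2-\eta^2})$ and $W_*=6(2\eta^2-\eta_+^2)F_*$. The measures $6\eta_+^2F\pm W$ are the balayages of the positive measures $6\eta_+^2F_*\pm W_*$ onto the bands. Balayage preserves positivity and decreases the potential, so for every genus
\be\label{speed}
|W|\le6\eta_+^2F,\qquad |Q^N|\le6\eta_+^2P^N\quad\text{on }\Lambda .
\ee
Also $P^N>0$ in the gaps.

We now derive exact equations for one band, omitting its index. Let $c=(a+b)/2$ and $\delta=(b-a)/2$. On the band,
\[
F=\frac{A(\eta)}{\pi\sqrt{(\eta-a)(b-\eta)}},\qquad W=\frac{B(\eta)}{\pi\sqrt{(\eta-a)(b-\eta)}},
\]
with $A>0$ and $B$ analytic. Subscripts $+$ and $-$ will denote values at $b$ and $a$. The characteristic velocities are $V_\pm=B_\pm/A_\pm$. Put $\p_\pm=\p_T+V_\pm\p_X$ and
\[
\beta_+=\frac{b_X}{A_+},\quad\beta_-=\frac{a_X}{A_-},\qquad D_\pm=B'_\pm-V_\pm A'_\pm,\qquad \hat D_\pm=A_\mp\frac{V_+-V_-}{2\delta}.
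\]
The equation $\p_TF+\p_XW=0$ reads
\[
A_T+B_X+a_X\frac{B-V_-A}{2(\eta-a)}-b_X\frac{B-V_+A}{2(b-\eta)}=0 .
\]
Letting $\eta\to b$ and $\eta\to a$, we obtain
\[
\p_TA_\pm+\p_X(V_\pm A_\pm)=\tfrac12A_\pm(D_\pm\beta_\pm-\hat D_\pm\beta_\mp).
\]
By (\ref{Wh}), $b_X$ and $a_X$ satisfy the same equations with zero right-hand side. Therefore
\be\label{beta}
\p_\pm\beta_\pm=-\tfrac12\beta_\pm(D_\pm\beta_\pm-\hat D_\pm\beta_\mp),\qquad \p_\pm\log\delta=-\hat D_\pm\beta_\mp ,
\ee
the second relation being immediate from (\ref{Wh}). The gradients of the other bands do not appear in (\ref{beta}).

\section{Thermodynamic scaling of the initial data}

Fix $\Lambda$. Let the density of bands $\varphi_0(\eta,X)$ and the logarithmic band width $\gamma_0(\eta,X)$ be smooth on $\Lambda\times\mathbb R$, bounded with all their derivatives, and bounded below by a positive constant. Assume $\int_\Lambda\varphi_0\,d\eta=1$, and put
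\[
J_0(\eta,X)=\int_{\eta_-}^\eta\varphi_0(\mu,X)\,d\mu,\qquad n_0=\varphi_0/\gamma_0 .
\]
Thus $n_0$ is the reciprocal of the function $\sigma$ of \cite{El}. The initial centres and half-widths of the bands are defined by
\be\label{data}
J_0(c_j^0(X),X)=\frac{j-1/2}{N},\qquad \delta_j^0(X)=\exp\{-N\gamma_0(c_j^0(X),X)\}.
\ee
Throughout, $N$ is large and $\eN=\log N/N$. We write
\[
\ell_j=-\log\delta_j,\qquad J^N(\eta)=N^{-1}\#\{j:c_j\le\eta\}.
\]
With $c_0=\eta_-$ and $c_{N+1}=\eta_+$, a spectrum belongs to the class $\mathcal C_K$ if
\[
c_{j+1}-c_j\ge\frac1{KN}\quad(0\le j\le N),\qquad \frac NK\le\ell_j\le KN\quad(1\le j\le N).
\]
The data (\ref{data}) lie in $\mathcal C_{K_0}$ for some $K_0$ independent of $N$ and $X$.

The letters $c,C$, when they denote constants, stand for positive numbers independent of $N$, $j$ and $X$. The symbol $O_*(\delta^m)$ denotes a quantity bounded by $N^C\delta^m$. Finally, $\|\psi\|_{BV}$ is the sum of $\sup|\psi|$ and the total variation of $\psi$.

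\section{The limiting integral equations and the kinetic solution}

For a measurable function $n\ge0$ on $\Lambda$, the integral equations of \cite{El} take the form
\be\label{NDR}
P+G(nP)=\Re z,\qquad Q+G(nQ)=4\Re z^3 .
\ee
They are solved on $\Lambda$ and then define $P,Q$ in the half-plane. Put $f=nP$, $v=nQ$ and $s=Q/P$. Then $v=sf$, and (\ref{NDR}) implies the second equation in (\ref{kin}).

\begin{lemma}\label{L1}
Let $0\le n\le K$ and $0<\alpha<1$. The equations (\ref{NDR}) have unique bounded solutions $P,Q\in C^\alpha(\Lambda)\cap BV$. Moreover $s\in C^1(\Lambda)$, and $D=Ps'$ satisfies
\be\label{D}
D(x)=12x^2-s(x)-\int_\Lambda2\mu\,\frac{s(x)-s(\mu)}{x^2-\mu^2}\,f(\mu)\,d\mu .
\ee
On $\Lambda$ we have $c\le P\le C$ and $c\le D\le C$. The map $n\mapsto(P,Q,D)$ from $L^\infty$ to $C^\alpha$ is smooth, with bounded derivatives. All bounds depend only on $\Lambda,K,\alpha$.
\end{lemma}

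\begin{proof}
If $\psi+G(n\psi)=r$, then (\ref{MP}) applied to $\pm n\psi$ gives $|G(n\psi)|\le\|r\|_\infty$. Hence $\|\psi\|_\infty\le2\|r\|_\infty$. The operator $G$ maps $L^\infty$ into $C^\alpha\cap W^{1,2}$ for every $\alpha<1$. The Fredholm alternative now gives existence, regularity and smooth dependence for $P$ and $Q$.

The function $P$ is superharmonic on the bounded set $\{P<0\}$, so this set is empty. Thus $P>0$ off $\Lambda$. If $P(x)=0$ for some $x\in\Lambda$, then $f(\mu)=O(|\mu-x|^\alpha)$, and
\[
P(x+iy)=\frac12\int\log\Big(1+\frac{y^2}{(x-\mu)^2}\Big)f(\mu)\,d\mu+O(y^2)=O(y^{1+\alpha}).
\]
This contradicts the Hopf lemma. So $P>0$ on $\Lambda$ as well, and $s\in C^\alpha$.

For $x>0$ let
\[
H_x=Q-s(x)P=4\Re z^3-s(x)\Re z-G[(s-s(x))f].
\]
The last density is $O(|\mu-x|^\alpha)$, so we may differentiate under the integral at $z=x$. This gives $s'(x)=D(x)/P(x)$ with $D$ as in (\ref{D}). It also gives $\nabla H_x(x+iy)\to(D(x),0)$ as $y\downarrow0$, locally uniformly in $x$. The integral in (\ref{D}) is bilinear in $(s,f)$ and maps $C^{\alpha'}\times L^\infty$ to $C^\alpha$ for $\alpha<\alpha'<1$. This proves the assertions on the regularity of $D$.

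To prove $D>0$, work in the quadrant $x,y>0$. The field $P^2\nabla s=P\nabla Q-Q\nabla P$ is divergence free. So there is a function $\chi$ with $\nabla\chi=P^2(-s_y,s_x)$, and
\[
L\chi:=\Delta\chi-2\nabla\log P\cdot\nabla\chi=0 .
\]
At the point $x+iy$ the field equals $P\nabla H_x-H_x\nabla P$, where $H_x=O(y)$ and $\nabla P=O(\log(1/y))$. Hence it tends to $(PD,0)$ as $y\downarrow0$. It vanishes on the imaginary axis. We may therefore take $\chi=0$ on both axes, and then $\chi_y(x,0)=P(x)D(x)$.

At infinity $\nabla s=(8x,-24y)+O(1/|z|)$. Integrating from the axes shows that $\chi>0$ on the two outer sides of every large square $(0,M)^2$. By the maximum principle, $\chi>0$ in the quadrant.

Near $x_0\in\Lambda$ we have $2|\nabla\log P|\le C\log(1/y)$. Define $\vartheta$ by $\vartheta(0)=0$, $\vartheta'(0)=1$ and $\vartheta''=2+4C\log(1/y)$. Fix a small $x_1\le1$, and then a small $y_1$ such that $\vartheta'\le2$ on $(0,y_1)$ and $2y_1\le x_1^2$. On the rectangle $|x-x_0|<x_1$, $0<y<y_1$, the function $\psi=\vartheta(y)-(x-x_0)^2$ satisfies $L\psi\ge0$. It is nonpositive on the bottom and lateral sides. Thus $\chi\ge c\psi$ in the rectangle, and $D(x_0)>0$.

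Finally, the set $\{0\le n\le K\}$ is weak-$*$ compact. By the uniform H\"older bounds, weak-$*$ convergence of $n$ implies convergence of $P,Q$ in $C^\alpha$, and then uniform convergence of $D$ by (\ref{D}). So the positive lower bounds are uniform.
\end{proof}

We now construct the kinetic solution with initial value $n_0$. Let $P_0(\cdot,X)$ and $f_0=n_0P_0$ correspond to $n_0(\cdot,X)$. For each $X$, solve the ordinary differential equation in $C(\Lambda)$
\[
\p_TY(\eta)=-\frac{Q(\eta)}{P_0(\eta,Y(\eta))},\qquad Y|_{T=0}=X,
\]
where $P,Q$ correspond to $n(\eta)=n_0(\eta,Y(\eta))$. By Lemma \ref{L1} the right-hand side is bounded, $C^1$ and globally Lipschitz. So $Y(\eta;X,T)$ exists for all $T$, and $|Y-X|\le CT$. By (\ref{NDR}),
\be\label{hod}
\mathcal H[Y](\eta):=\int_X^{Y(\eta)}P_0(\eta,Y')\,dY'+\int_\Lambda G(\eta,\mu)\int_X^{Y(\mu)}f_0(\mu,Y')\,dY'\,d\mu=-4\eta^3T .
\ee
Differentiating (\ref{hod}) in $X$ shows that $P_0Y_X$ solves the first equation in (\ref{NDR}). Hence
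\[
Y_X=P/P_0,\qquad Y_T+sY_X=0,\qquad f=f_0Y_X,\qquad v=-f_0Y_T ,
\]
where initial quantities are evaluated at $(\eta,Y)$. It follows that $f(\eta;X,T)$ solves (\ref{kin}) for all $T\ge0$.

The velocity $s$ is $C^1$ in $(\eta,X)$, and $Y$ is the inverse of the flow $\mathcal X(\eta,Y,T)$ of $dX/dT=s(\eta;X,T)$. We have $\mathcal X_Y=P_0/P$, and the variational equation gives $\mathcal X_\eta=\mathcal X_Y\int_0^T(s_\eta/\mathcal X_Y)\,dT'$. Therefore
\be\label{tau}
Y_\eta=-\frac{\tau}{P_0},\qquad\tau=\int_0^TD\,dT',\qquad cT\le\tau\le CT ,
\ee
the integral being taken along the characteristic.

Define the transported counting function, density of bands and band width by
\be\label{gam}
J=J_0(\eta,Y),\qquad\varphi=\p_\eta J,\qquad\gamma=\frac\varphi n=\Big(\gamma_0-\tau\,\frac{\p_XJ_0}{f_0}\Big)(\eta,Y).
\ee
For bounded $T$, the function $\gamma$ is Lipschitz in $(X,T)$ and is $C^\alpha$ in $\eta$ for every $\alpha<1$. Put
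\be\label{Tstar}
T_*=\sup\{T:\ \inf\gamma>0\ \text{ on }\Lambda\times\mathbb R\times[0,T]\}.
\ee
By (\ref{tau}), $T_*>0$, and $T_*$ is finite exactly when $\p_XJ_0>0$ somewhere. Since $\p_Xc_j^0=-\p_XJ_0/\varphi_0$, this means that band centres decrease somewhere.

At every time $T>T_*$ the function $\varphi$ takes negative values. Indeed, fix $T'\in(T_*,T)$. There are characteristics on which $\gamma$ falls below any given positive number by the time $T'$. On them $\p_XJ_0/f_0\ge c/T'$, so $\gamma$ continues to decrease at a rate bounded below.

\section{The thermodynamic limit for the wavenumbers and velocities}

Write $F_j$ for the restriction of $F$ to $I_j$, and put
\[
p_j(\eta)=\eta-\sum_{k\ne j}GF_k(\eta)-\int\log(\eta+\mu)F_j(d\mu).
\]
Define $q_j$ in the same way from $4\eta^3$ and $W$, and let $D_j=q_j'(c_j)-U_jp_j'(c_j)$.

\begin{lemma}\label{L2}
Let the spectrum belong to $\mathcal C_K$, with $N\ge N_0(K)$.

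(a) We have $f_j\le2\eta_+/\ell_j$ and
\be\label{dNDR}
(\ell_j+\log4c_j)f_j+\sum_{k\ne j}G(c_j,c_k)f_k=c_j+O(e^{-cN}).
\ee
The same equation holds for the $w_j$, with $4c_j^3$ on the right.

(b) Let $0\le n\le K'$ and $d\ge1/N$, and suppose that
\[
\Big|\sum_{c_k\le\eta}\ell_k^{-1}-\int_{\eta_-}^\eta n\,d\mu\Big|\le d\qquad(\eta\in\Lambda).
\]
Let $P,Q,D$ correspond to $n$. Then
\[
\ell_jf_j=P(c_j)+O(d\log N),\quad \ell_jw_j=Q(c_j)+O(d\log N),\quad D_j=D(c_j)+O(d\log^2N).
\]
Also $P^N(z)=P(z)+O(d\log N)$ for $z\in\Lambda+i[0,1]$ at distance at least $N^{-3}$ from the centres.

(c) We have $c\le Nf_j\le C$ and $c\le D_j\le C$. For the $j$-th band,
\[
A_\pm=f_j+O_*(\delta_j),\qquad V_\pm=U_j\pm\frac{\delta_jD_j}{f_j}+O_*(\delta_j^2),\qquad D_\pm,\hat D_\pm=D_j+O_*(\delta_j).
\]
\end{lemma}

\begin{proof}
(a) On $I_j$ we have $f_j\log(\eta_-/\delta_j)\le GF_j\le\eta_+$, which bounds $f_j$. By (\ref{speed}), $w_j=O(1/N)$ as well.

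The equation $P^N=0$ on $I_j$ says that $-\int\log|\eta-\mu|F_j(d\mu)=p_j(\eta)$. The function $p_j$ is holomorphic and $O(\log N)$ in the disc $|\eta-c_j|<1/(2KN)$. Expand it in Chebyshev polynomials, $p_j(c_j+\delta_j\xi)=\sum_m\hat p_m\mathsf T_m(\xi)$. The classical formula for the logarithmic potentials of $\mathsf T_m(\xi)/\sqrt{1-\xi^2}$ gives
\[
f_j\log(2/\delta_j)=\hat p_0,\qquad A=f_j+\sum_{m\ge1}m\hat p_m\mathsf T_m .
\]
Since $\hat p_m=O((CN\delta_j)^m\log N)$, we obtain (\ref{dNDR}) and, on $I_j$,
\be\label{Aexp}
A(\eta)=f_j+(\eta-c_j)p_j'(c_j)+O_*(\delta_j^2),\qquad A'(\eta)=p_j'(c_j)+O_*(\delta_j).
\ee
The same relations hold for $B$, $w_j$, $q_j$.

(b) Summation by parts gives
\[
\Big|\sum_k\psi(c_k)/\ell_k-\int\psi n\,d\mu\Big|\le d\,\|\psi\|_{BV}.
\]
Take $\psi=P\min(G(z,\cdot),4\log N)$, whose norm is $O(\log N)$. We get
\[
\sum_kG(z,c_k)\frac{P(c_k)}{\ell_k}=G(nP)(z)+O(d\log N)
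\]
for the stated $z$. The same holds for $z=c_j$ when the $j$-th term is omitted.

Let $\tilde F$ be the sum of the arcsine distributions on the bands $I_k$ with masses $P(c_k)/\ell_k$. On $I_j$, the $j$-th term of $G\tilde F$ is $P(c_j)+O(1/N)$. So (\ref{NDR}) shows that $G(F-\tilde F)=O(d\log N)$ on the bands. By the maximum principle this holds everywhere, which proves the estimate for $P^N$. By (\ref{dNDR}), $P^N(c_j+iN^{-3})=\ell_jf_j+O(\eN)$, and the estimate for $f_j$ follows. The proof for $w_j$ is the same.

Next, by definition,
\[
D_j=12c_j^2-U_j-\sum_{k\ne j}2c_k\frac{U_j-U_k}{c_j^2-c_k^2}f_k+O(e^{-cN}).
\]
We may assume that $d\log N$ is small; otherwise the claim follows from (\ref{speed}), which gives $D_j=O(\log N)$. Replacing $U_k$ by $s(c_k)$ and $f_k$ by $P(c_k)/\ell_k$ then costs $O(d\log^2N)$. The function $2\mu P(\mu)(s(c_j)-s(\mu))/(c_j^2-\mu^2)$ is bounded, and its variation on $|\mu-c_j|\ge1/N$ is $O(\log N)$. So the sum differs from the integral in (\ref{D}) by $O(d\log^2N)$.

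(c) Apply (b) to $n=\sum_k(KN/\ell_k)\mathbf 1_{[c_k,c_k+1/(KN))}\le K^2$, with $d=K/N$. Lemma \ref{L1} gives the two-sided bounds, and (\ref{Aexp}) gives the expansions.
\end{proof}

We record two consequences for the initial data. Let $F_0,P_0^N,f_j^0$ denote the initial values of $F,P^N,f_j$. Part (b) applies with $n=n_0$ and $d=O(1/N)$, so $Nf_j^0=(P_0/\gamma_0)(c_j^0)+O(\eN)$. The leading terms define a measure whose distribution function is within $O(1/N)$ of that of $f_0$. The remaining masses are $O(\eN/N)$ each. Hence, for every $X$,
\be\label{BV}
\Big|\int\psi\,(F_0-f_0)\,d\eta\Big|\le\frac CN\big(\|\psi\|_{BV}+\log N\,\|\psi\|_{L^1}\big).
\ee

The second consequence is
\be\label{df}
|\p_Xf_j^0|\le CN .
\ee
To see this, parametrize each band by $\eta=c_k+\delta_k\xi$, and let $\dot F$ be obtained by differentiating the $\xi$-densities of $F_0$ in $X$. Differentiate $GF_0=\eta$ at fixed $\xi$. The derivative of the kernel is $O(N)$ and the mass of $F_0$ is $O(1)$. So $G\dot F=O(N)$ on the bands, and hence everywhere. The mass of $\dot F$ on $I_j$ is proportional to the flux of $\nabla G\dot F$ through the circle of radius $1/(2K_0N)$ about $c_j$. The interior gradient estimate for harmonic functions now gives (\ref{df}).

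\section{Thermodynamic limit of solutions of the Whitham equations}

The next theorem makes no assumption on the spectrum at positive times.

\begin{theorem}\label{T1}
Consider the classical solution of (\ref{Wh}) with data (\ref{data}). There is a constant $C$, depending only on $\Lambda,\varphi_0,\gamma_0$, such that for all large $N$ and all $0\le T<T_N$,
\be\label{count}
\sup_{\eta,X}|J^N-J|\le C(1+T)\,\eN .
\ee
Moreover, for all $h\in C^2(\Lambda)$, all $X$ and all $X_1<X_2$,
\begin{align}
\Big|\int_0^T\!\!\int_\Lambda h\,(W-sf)\,d\eta\,dT'\Big|&\le C\|h\|_{C^2}\,T\,\eN,\label{flux}\\
\Big|\int_{X_1}^{X_2}\!\!\int_\Lambda h\,(F-f)\,d\eta\,dX\Big|&\le C\|h\|_{C^2}\,(T+X_2-X_1)\,\eN .\label{weak}
\end{align}
\end{theorem}

\begin{proof}
Fix $(X,T)$ with $T>0$. Let $\mathcal H^N$ be the functional (\ref{hod}) with $P_0^N,F_0$ in place of $P_0,f_0$.

\emph{Step 1: an exact equation at finite genus.} By Sard's theorem, almost every $\eta$ is a regular value of all the edges, both on the strip and on the segment $\{X\}\times[0,T]$. Fix such an $\eta$ which is not an edge at $(X,T)$. The level curves $r=\eta$ of the edges are characteristics. Away from them the forms
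\[
P^N(\eta)\,dX-Q^N(\eta)\,dT,\qquad F(\eta)\,dX-W(\eta)\,dT
\]
are closed, by (\ref{Wh}).

The first form has continuous coefficients, which vanish on the level curves. The second vanishes on the gap side of a level curve. On the band side it equals $k_1\varrho^{-1/2}d\varrho+k_2\varrho^{1/2}dT$, where $\varrho=|\eta-r|$ and $k_1,k_2$ are smooth. So both forms have continuous primitives on the strip, and these are constant along each level curve.

The primitives are also constant along the integral curves of $dX/dT=Q^N/P^N$ where $\eta$ is in a gap, and of $dX/dT=W/F$ where $\eta$ is in a band. Follow such a curve backwards from $(X,T)$. If it reaches a level curve, continue along that curve. By (\ref{speed}) we arrive at a point $(Y^N(\eta),0)$ with $|Y^N-X|\le6\eta_+^2T$. Then
\be\label{exact}
\int_X^{Y^N(\eta)}P_0^N\,dY'=-\int_0^TQ^N\,dT',\qquad\int_X^{Y^N(\eta)}F_0\,dY'=-\int_0^TW\,dT' .
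\ee
By (\ref{PQN}), this gives $\mathcal H^N[Y^N]=-4\eta^3T$ almost everywhere. The path crosses no edge, so also
\be\label{JN}
|J^N(\eta;X,T)-J_0(\eta,Y^N(\eta))|\le C/N .
\ee

\emph{Step 2: the kinetic solution nearly satisfies this equation.} Let $\mathcal R=\mathcal H[Y]-\mathcal H^N[Y]$. In the double integrals split $\int_X^{Y(\mu)}=\int_X^{Y(\eta)}+\int_{Y(\eta)}^{Y(\mu)}$, and use $P_0+Gf_0=\eta=P_0^N+GF_0$. The single integrals cancel exactly, and we are left with
\[
\mathcal R(\eta)=\int_\Lambda G(\eta,\mu)\int_{Y(\eta)}^{Y(\mu)}(f_0-F_0)(\mu,Y')\,dY'\,d\mu .
\]
By (\ref{tau}), $Y(\cdot)$ is decreasing with $|Y_\eta|\le CT$. Let $\theta(Y')$ be its inverse, and interchange the integrations. The variable $Y'$ runs over an interval of length at most $CT$. For each $Y'$, the variable $\mu$ runs over the component of $\Lambda\setminus\{\theta(Y')\}$ that does not contain $\eta$.

If $|\theta(Y')-\eta|\ge1/N$, the $\mu$-integral is $O(\eN)$ by (\ref{BV}). The other values of $Y'$ have measure at most $CT/N$. For them the $\mu$-integral is bounded, since $Gf_0,GF_0\le\eta_+$ on $\Lambda$. Thus $\|\mathcal R\|_\infty\le CT\eN$.

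\emph{Step 3: comparison.} Put
\[
\nu(\eta)=\int_{Y(\eta)}^{Y^N(\eta)}F_0\,dY',\qquad\Theta(\eta)=\int_{Y(\eta)}^{Y^N(\eta)}P_0^N\,dY' .
\]
By (\ref{exact}) these functions are measurable, and $\nu\in L^p$ for $p<2$. Step 1 and (\ref{hod}) give $\Theta+G\nu=\mathcal R$ almost everywhere. Since $F_0,P_0^N\ge0$, we have $\Theta\nu\ge0$. Applying (\ref{MP}) to $\pm\nu$, we find
\be\label{comp}
|G\nu|\le CT\eN\ \text{ in the half-plane},\qquad|\Theta|\le CT\eN\ \text{ a.e. on }\Lambda .
\ee

\emph{Step 4: conclusion.} Extend $h$ to a $C^2$ function $\tilde h$ with compact support in the half-plane. Then $\int h\nu=-\frac1{2\pi}\iint\Delta\tilde h\;G\nu=O(\|h\|_{C^2}T\eN)$. By (\ref{exact}) and $v=-f_0Y_T$,
\[
-\int_0^T(W-v)\,dT'=\nu+\int_X^{Y(\eta)}(F_0-f_0)\,dY' .
\]
We integrate the last term against $h$, interchange the integrations and use (\ref{BV}). This proves (\ref{flux}). The estimate (\ref{weak}) follows from (\ref{flux}), (\ref{BV}) and the two conservation laws.

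It remains to prove (\ref{count}). By Lemmas \ref{L1} and \ref{L2}(b), $P_0^N(\eta,Y')\ge c$ unless $\eta$ is within $N^{-3}$ of a centre $c_j^0(Y')$. Let $S(\eta)$ be the measure of the set of such exceptional $Y'$ in $[X-CT,X+CT]$. Then $\int S\,d\eta\le CTN^{-2}$. So $S\le T/N$ outside a set of $\eta$ of measure $C/N$.

Outside this set, (\ref{comp}) gives $|Y^N-Y|\le CT\eN$, and (\ref{JN}) gives (\ref{count}). Now $J^N$ is monotone in $\eta$, $J$ has Lipschitz constant $C(1+T)$, and the two agree at $\eta_\pm$. So (\ref{count}) extends to all $\eta$.
\end{proof}

\section{The breaking time}

\begin{theorem}\label{T2}
With $T_*$ given by (\ref{Tstar}), $\displaystyle\lim_{N\to\infty}T_N=T_*$. For every $T_1<T_*$ and $\alpha<1$, uniformly in $j$, $X$ and $T\le T_1$,
\[
\frac{\ell_j}N=\gamma(c_j)+O(N^{-\alpha}),\qquad Nf_j=\frac{f}{\varphi}(c_j)+O(N^{-\alpha}),\qquad V_\pm=s(c_j)+O(N^{-\alpha}),
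\]
where $V_\pm$ are the characteristic velocities of the $j$-th band.
\end{theorem}

\begin{proof}
Suppose that $T_*<T<T_N$ for infinitely many $N$. By (\ref{count}), $J(\cdot;X,T)$ is then nondecreasing for every $X$. But $\varphi$ takes negative values at time $T$. Hence $\limsup T_N\le T_*$.

For the converse, fix $T_1<T_*$ and $\alpha\in(1/2,1)$. Put $\p_U=\p_T+U_j\p_X$, and let $Y_j(X,T)$ be the initial point of the trajectory of $\p_U$ through $(X,T)$. Define
\[
\bar\beta=\frac{\p_Xc_j^0}{f_j^0}(Y_j),\qquad e_\pm=\beta_\pm-\bar\beta,\qquad
\Gamma(T)=\sup_{j,\,X,\,T'\le T}\Big|\frac{\ell_j}N-\gamma(c_j;X,T')\Big| .
\]
By Section 5,
\be\label{bb}
\frac{\bar\beta}N=-\frac{\p_XJ_0}{f_0}\big(c_j^0(Y_j),Y_j\big)+O(\eN).
\ee
Initially $\Gamma=0$ and $e_\pm=O_*(\delta)$. Let $K\ge2K_0$ be a constant to be chosen. Assume that on some interval $[0,T_2]$, $T_2\le T_1$, the solution exists and
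\be\label{boot}
\text{the spectrum is in }\mathcal C_K,\qquad|e_\pm|\le1\ \text{ for all bands},\qquad\Gamma\le N^{-1/2}.
\ee
These bounds keep the solution in a compact set and bound its gradient. So it suffices to improve each of them for $N\ge N_0(K)$: continuity and the continuation criterion then give $T_N>T_1$. Below, $C$ may depend on $K$, while $C_0$ denotes constants that do not.

\emph{Step 1: gradients.} Fix a band and omit its index. Conservation of $f_j$ gives $\p_XY_j=f_j/f_j^0(Y_j)=O(1)$. We have $\p_UY_j=0$ and $V_\pm-U_j=O_*(\delta)$. With (\ref{df}), this shows that
\[
\p_\pm\bar\beta=O_*(\delta),\qquad\p_\pm\log\delta^0(Y_j)=O_*(\delta).
\]
Put $\kappa=D_j\bar\beta/2=O(N)$. Equations (\ref{beta}) and Lemma \ref{L2}(c) yield
\be\label{e}
\p_\pm e_\pm=-\kappa(e_\pm-e_\mp)+O(|e_+|+|e_-|)+O_*(\delta),\qquad\p_\pm\log\delta=-2\kappa+O(1).
\ee
From $\p_Ub=(U_j-V_+)b_X$ and $\p_Ua=(U_j-V_-)a_X$ we also get
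\be\label{U}
\p_Uc=O_*(\delta),\qquad\p_U\ell=D_j\Big(\bar\beta+\frac{e_++e_-}2\Big)+O_*(\delta).
\ee

Where $\kappa<0$, equation (\ref{e}) allows $e_\pm$ to grow at a rate of order $N$. The band width grows at the same rate, which suggests the weight
\[
\rho=\max\{\delta,\ \delta^0(Y_j)\}.
\]
Recall that $\bar\beta$ is constant along $\p_U$. By (\ref{U}), $\rho=\delta$ where $\bar\beta<-2$, and $\rho=\delta^0(Y_j)$ where $\bar\beta>2$. Elsewhere $\kappa=O(1)$. In all three cases
\[
\kappa+\p_\pm\log\rho\ge|\kappa|-C
\]
almost everywhere along characteristics.

Let $\zeta_\pm=e_\pm/\rho$ and $Z(T)=\sup_X\max|\zeta_\pm|$. Then (\ref{e}) gives
\[
\p_\pm|\zeta_\pm|\le|\kappa|\,(Z-|\zeta_\pm|)+CZ+N^C .
\]
Put $\Psi(T)=Z(0)+\int_0^T(CZ+N^C)\,dT'$. Then
\[
\p_\pm(|\zeta_\pm|-\Psi)\le-|\kappa|(|\zeta_\pm|-\Psi)+CN(Z-\Psi)^+ .
\]
Hence $(Z-\Psi)^+\le CN\int_0^T(Z-\Psi)^+dT'$, and so $Z\le\Psi$. Gronwall's inequality now gives $Z\le N^C$. Since $\rho\le e^{-N/K}$, we conclude that $e_\pm=O(e^{-cN})$.

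\emph{Step 2: widths.} Fix $(X,T)$ and $\alpha<\alpha'<\alpha''<1$. The function $1/\gamma$ is in $C^{\alpha''}(\Lambda)$. Mollifying it on the scale $1/N$ and using (\ref{count}), we obtain
\be\label{disc}
\Big|\sum_{c_k\le\eta}\frac1{N\gamma(c_k)}-\int_{\eta_-}^\eta n\,d\mu\Big|\le CN^{-\alpha'} .
\ee
Put
\[
\tilde n=n+KN\sum_k\Big(\frac1{\ell_k}-\frac1{N\gamma(c_k)}\Big)\mathbf 1_{[c_k,c_k+1/(KN))}.
\]
Then $\|\tilde n-n\|_\infty\le C\Gamma$, so $\tilde n>0$. Lemma \ref{L2}(b) applies to $\tilde n$ with $d=CN^{-\alpha'}$. By the Lipschitz dependence in Lemma \ref{L1},
\be\label{pt}
|\ell_jf_j-P(c_j)|+|U_j-s(c_j)|+|D_j-D(c_j)|\le C(\Gamma+N^{-\alpha}).
\ee

Now follow the trajectory of $\p_U$ that starts at $Y_j$, and put $\eta=c_j^0(Y_j)$. By (\ref{U}), $c_j-\eta$ is exponentially small on it. We have $\p_UY(\eta)=(U_j-s(\eta))Y_X$, so (\ref{pt}) gives $|Y(\eta)-Y_j|\le C(\Gamma+N^{-\alpha})$. By (\ref{gam}),
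\[
\p_U\gamma(\eta)=-D(\eta)\,\frac{\p_XJ_0}{f_0}(\eta,Y(\eta))+O(|U_j-s(\eta)|).
\]
Comparing this with (\ref{U}) and (\ref{bb}), we find
\[
\p_U\big(\ell_j/N-\gamma(\eta)\big)=O(\Gamma+N^{-\alpha}).
\]
Gronwall's inequality gives $\Gamma\le CN^{-\alpha}$. In particular $N/C_0\le\ell_j\le C_0N$. So by (\ref{pt}) and Lemma \ref{L2}(a), $f_j\le C_0/N$ and $\ell_jf_j\ge1/C_0$.

\emph{Step 3: gaps.} Let $g=c_{j+1}-c_j$ with $1\le j<N$. By (\ref{count}) and the lower bound on $\varphi$, we have $g\le C\eN$. Put $h_k=f_k(U_k-U_j)$, so that $h_j=0$. By Lemma \ref{L2}(a), the $h_k$ satisfy the system (\ref{dNDR}) with right-hand sides $4c_i^3-U_jc_i$, $i=1,\dots,N$. Subtracting the $j$-th equation from the next one gives
\[
\big(\ell_{j+1}+O(\log N)\big)|h_{j+1}|\le C_0g+2g\sum_{k\ne j,j+1}\frac{|h_k|}{d_k},\qquad d_k=\operatorname{dist}(c_k,[c_j,c_{j+1}]).
\]
Since $s$ is Lipschitz, (\ref{pt}) gives $|h_k|\le N^{-1}(C_0d_k+CN^{-\alpha})$. The sum is therefore at most $C_0+CN^{-\alpha}\log N$. Hence $|U_{j+1}-U_j|\le C_0g$.

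By Step 1 and (\ref{bb}), $|\p_Xc_{j+1}|\le C_0$. So (\ref{U}) gives
\[
\p_Ug=(U_j-U_{j+1})\p_Xc_{j+1}+O(e^{-cN})\ge-C_0g-O(e^{-cN}),
\]
and thus $g\ge1/(C_0N)$ on $[0,T_2]$. The two end gaps obey the same bound, because $a_1$ and $b_N$ stay within their initial ranges.

We now choose $K$ larger than twice the constants $C_0$ obtained in Steps 2 and 3. All the bounds (\ref{boot}) are then improved, and $\liminf T_N\ge T_*$. The asymptotic formulas follow from (\ref{pt}), Lemma \ref{L2}(c) and the identity $P/\gamma=f/\varphi$.
\end{proof}

We turn to constant band centres, for which $T_*=\infty$. If $\gamma_0$ is also independent of $X$, the solution is constant. Otherwise put
\[
\gamma_*=\inf\{\gamma_0(\eta,X):\ \p_X\gamma_0(\eta,X)\ne0\}>0 .
\]

\begin{theorem}\label{T3}
Let $\p_X\varphi_0\equiv0$ and $\p_X\gamma_0\not\equiv0$. Then $T_N$ is finite, the first derivatives of the solution are unbounded as $T\uparrow T_N$, and
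\[
T_N\ge cN^{-3/2}e^{\gamma_*N},\qquad\lim_{N\to\infty}\frac{\log T_N}N=\gamma_* .
\]
If $\gamma_0=\gamma_*$ at some point $(\eta_*,X_*)$ where $\p_X^2\gamma_0>0$, then also $T_N\le CN^{-3/2}e^{\gamma_*N}$.
\end{theorem}

\begin{proof}
The edges are constant along characteristics. Hence $b_j-c_j^0$ and $c_j^0-a_j$ stay in the range of $\delta_j^0$. The spectrum therefore remains in a fixed class $\mathcal C_K$ for all $T<T_N$, and only the gradient can blow up.

On the characteristic of either edge of the $j$-th band that starts at $Y$, we have
\[
\tfrac12\delta_j^0(Y)\le\delta\le\bar\delta_j:=\sup_X\delta_j^0 .
\]
By (\ref{beta}), the quantities $\omega_\pm=\beta_\pm\sqrt\delta$ satisfy the exact Riccati equations
\[
\p_\pm\omega_\pm=-\frac{D_\pm}{2\sqrt\delta}\,\omega_\pm^2 .
\]
By Lemma \ref{L2}(c), $c\le D_\pm\le C$ uniformly in time. Initially $\omega_\pm$ is a positive multiple, of order $N$, of $\pm\sqrt{\delta_j^0}\,\p_X\delta_j^0$. So one of $\omega_\pm$ is negative wherever $\p_X\delta_j^0\ne0$. Integrating the equations for $1/\omega_\pm$, we obtain, for every such $j$ and $Y$,
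\be\label{life}
\frac{c}{N\max_k\sup_X|\p_X\delta_k^0|}\ \le\ T_N\ \le\ \frac{C}{N|\p_X\delta_j^0(Y)|}\left(\frac{\bar\delta_j}{\delta_j^0(Y)}\right)^{1/2}.
\ee

If $\gamma_0(\eta,\cdot)$ is not constant, each of its values is a limit of values taken at noncritical points. So $\gamma_0(\eta,\cdot)\ge\gamma_*$. A nonnegative function $\psi$ on $\mathbb R$ with $|\psi''|\le C$ satisfies $\psi'^2\le2C\psi$. Thus, for each nonconstant band,
\[
\bar\delta_k\le e^{-\gamma_*N},\qquad|\p_X\delta_k^0|\le CN\sqrt{\gamma_0-\gamma_*}\,e^{-\gamma_0N}\le C\sqrt N\,e^{-\gamma_*N}.
\]
With (\ref{life}), this proves the lower bound.

Given $\varepsilon>0$, choose $(\eta,Y)$ with $\p_X\gamma_0\ne0$ and $\gamma_0<\gamma_*+\varepsilon$. Take a centre $c_j^0$ within $C/N$ of $\eta$. Then (\ref{life}) gives $T_N\le C_\varepsilon e^{(\gamma_*+2\varepsilon)N}$, which proves the limit.

Under the last hypothesis, $X_*$ is a minimum point of $\gamma_0(\eta_*,\cdot)$. Take $c_j^0$ within $C/N$ of $\eta_*$, and $Y=X_*+N^{-1/2}$. At $(c_j^0,Y)$ we have $\gamma_0\le\gamma_*+C/N$ and $\p_X\gamma_0\ge cN^{-1/2}$. Now (\ref{life}) gives the upper bound.
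\end{proof}

The kinetic solution depends on the data only through $n_0=\varphi_0/\gamma_0$, but the breaking time does not. For a given $n_0$, choosing $\varphi_0$ bounded with $\p_XJ_0$ large somewhere makes $T_*$ as small as we please. Choosing $\varphi_0$ constant makes $T_N$ exponentially large or infinite. In particular, every kinetic solution constructed in Section 4 is, on every bounded time interval, a limit of classical solutions of the Whitham equations.

\section{Limits of the averaged conservation laws}

The averaged KdV densities and fluxes are the coefficients of $dp$ and $dq$ at infinity \cite{FFM}. By (\ref{PQN}) they are, up to numerical factors, the moments
\[
I_k^N=\int\eta^{2k+1}F\,d\eta,\qquad\Omega_k^N=\int\eta^{2k+1}W\,d\eta,\qquad k=0,1,\dots
\]
Theorem \ref{T1} with $h=\eta^{2k+1}$ controls the space integrals of $I_k^N$ and the time integrals of $\Omega_k^N$ for all $T<T_N$. In the setting of Theorem \ref{T3}, averages over windows of length $1+T$ are thus accurate to $O(\log N/N)$ up to exponentially long times. For $T\le T_1<T_*$ no averaging is needed. By (\ref{disc}) and (\ref{pt}), for every $\alpha<1$,
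\[
I_k^N=\int_\Lambda\eta^{2k+1}f\,d\eta+O(N^{-\alpha}),\qquad\Omega_k^N=\int_\Lambda\eta^{2k+1}sf\,d\eta+O(N^{-\alpha}),
\]
uniformly in $X$ and $T$. This justifies the limiting conservation laws of \cite{El} along actual solutions.

Our results concern the passage from the Whitham equations to the kinetic equation, and do not address the approximation of the KdV equation itself. The proofs use $\eta_->0$ and $\inf\gamma_0>0$, so spectra reaching the origin and condensates are not covered. The continuation beyond $T_N$, where one expects the genus to increase, is also left open.

\end{document}
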